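\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\ra}{\rightarrow}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\tC}{\widetilde C}
\newcommand{\tcC}{\widetilde{\mathcal C}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
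\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Alb}{Alb}

\begin{document}

\title{Prym varieties with real multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14H40, 14H30, 14G35}
\keywords{Prym variety, Prym map, Hilbert modular variety}

\begin{abstract}
Consider a family of Prym varieties whose generic endomorphism algebra is a totally real field of degree equal to their dimension. We prove that its number of moduli is bounded by an absolute constant, whatever the field and the genus, degree, monodromy and ramification of the coverings. For coverings of degree at least $3$ the bound is $3$, and the families arising from cyclic coverings of genus $2$ curves attain it. For double coverings we obtain the bound $11$, and the bound $6$ for fields with full Galois group; here $5$ moduli occur.
\end{abstract}

\maketitle

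\section{Introduction}

Let $f:\tC\ra C$ be a finite map of degree $n\geq 2$ between connected smooth complex projective curves. It may be ramified and it need not be Galois. Its Prym variety is
$$
P(f):=(\Ker \Nm_f)^0\subset J\tC .
$$
The case $C=\PP^1$ gives all Jacobians. By the {\it number of moduli} of an irreducible family of Prym varieties we mean the dimension of its image in the moduli space of polarized abelian varieties.

Prym maps are one of the few ways to parametrize a moduli space of abelian varieties by curves. In \cite{lo} Lange and Ortega showed that the Prym map on the space $\cR_{2,7}$ of \'etale cyclic coverings of degree $7$ of genus $2$ curves dominates a Shimura threefold. This is the first member of a series. Let $p\geq 7$ be a prime and $f\in\cR_{2,p}$. Then $P(f)\simeq JC_0\times JC_0$, where $C_0$ is the quotient of $\tC$ by a lift of the hyperelliptic involution \cite{o}. The factor $JC_0$ is the Prym variety of a covering $C_0\ra\PP^1$ of degree $p$. It has dimension $\frac{p-1}{2}$ and real multiplication by $\QQ(\cos\frac{2\pi}{p})$ \cite{e}, and for very general $f$ this field is its whole endomorphism algebra \cite{nops}. It depends on $3$ moduli \cite{lo,ag}. So one obtains a threefold in a Hilbert modular variety of dimension $\frac{p-1}{2}$, which fills that variety for $p=7$.

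It is natural to ask whether other coverings can do better. Which Hilbert modular varieties can be parametrized by Prym varieties, and how large can a family of Prym varieties with real multiplication be? We show that its dimension is bounded by an absolute constant.

For a totally real field $F$ of degree $e$, let $I$ be the set of its real embeddings and $G$ the Galois group of its normal closure. The group $G$ acts transitively on $I$. One of our bounds depends on the following condition.
$$
(*)\quad\left\{\begin{array}{l}
\mbox{There is a subset $T\subset I$ with $3$ elements whose stabilizer in $G$}\\
\mbox{has no orbit of length $1$ or $2$ in $I\setminus T$.}
\end{array}\right.
$$
It holds if $e\geq 6$ and $G$ is the symmetric or the alternating group. It also holds if $F/\QQ$ is Galois of degree divisible by $3$.

\begin{thm}\label{main}
Consider an irreducible family of coverings of degree $n$. Suppose that its very general Prym variety $P$ satisfies $\End_\QQ(P)=F$, where $F$ is a totally real field of degree $e=\dim P$. Let $d$ be the number of moduli of the Prym varieties.

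{\em (i)} If $n\geq 3$, then $d\leq 3$.

{\em (ii)} If $n=2$, then $d\leq 11$. If moreover $d=e$, then $e\leq 8$.

{\em (iii)} If $n=2$ and $F$ satisfies $(*)$, then $d\leq 6$.
\end{thm}

The families above show that (i) is sharp, for infinitely many $e$. The theorem also implies that they cannot be enlarged.

\begin{cor}
For every prime $p\geq 7$, the closure of the threefold given by $\cR_{2,p}$ is an irreducible component of the closure of the locus of Jacobians in its Hilbert modular variety. It is not contained in the closure of any family of larger dimension, in that variety, of Prym varieties of coverings of degree $\geq 3$.
\end{cor}

Indeed, the very general member of a larger family would again have endomorphism algebra $\QQ(\cos\frac{2\pi}p)$. The case $d=e$ of the theorem reads as follows.

\begin{cor}
If the very general member of a Hilbert modular variety of dimension $e$ is isogenous to the Prym variety of a covering, then $e\leq 8$. If the covering has degree $\geq 3$, then $e\leq 3$.
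\end{cor}

Double coverings are a true exception. The classical Prym map $\cR_6\ra\cA_5$ is dominant \cite{ds}, so its image contains an open subset of a Hecke translate of any Hilbert modular fivefold. Hence $d=5$ occurs for every totally real quintic field. We do not determine the optimal constant for $n=2$; it lies between $5$ and $11$.

Earlier results concern mostly the question whether a Shimura variety is {\it contained} in a locus of Jacobians or Prym varieties. For Hilbert modular varieties and the Torelli locus this was excluded by de Jong and Zhang \cite{dz} for $e>4$, and by Bainbridge and M\"oller \cite{bm} for $e=4$. A recent preprint of Chen \cite{ch} excludes all Shimura varieties of positive dimension in genus $\geq 1000$. The question for Prym loci was raised in \cite{cfgp} and studied for Galois coverings in \cite{gm}. For double coverings, Colombo and Frediani \cite{cf} bound the dimension of a totally geodesic subvariety by a function which grows with the genus. The bound of Ciliberto, van der Geer and Teixidor i Bigas \cite{cgt} for families of Jacobians with extra endomorphisms also grows with the genus. Theorem \ref{main} bounds the {\it intersections} of Prym loci with Hilbert modular varieties, and it does so uniformly.

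The proof compares two facts. Fix the periods of $k$ of the $e$ eigenforms of $F$, where $k=2$ if $n\geq3$ and $k=3$ if $n=2$. These eigenforms then extend to closed $1$-forms on the total space of the remaining family of curves. Their product is an adjoint form in the sense of Collino, Pirola and Zucconi \cite{cp,pz}. A theorem of Castelnuovo--de Franchis type shows that this product must have a nonzero component along some other eigenform. On the other hand, all such components vanish once $d$ is large. The reason is that the square norm of a component is an intersection number of two kinds of classes. Those of the first kind are permuted by $G$, whereas those of the second kind are rational. So Galois conjugation turns a trivial vanishing into a nontrivial one.

This vanishing is an analogue, on arbitrary subvarieties, of Nori's theorem \cite{n}. It must fail for Prym fivefolds, in accordance with the work of Fakhruddin \cite{fa}. Squares of classes built from the Betti coordinates of the Abel map are also used in \cite{ch}, on Shimura curves and in combination with the Hodge index theorem.

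In Section 2 we fix the notation and show that any $d$ of the periods are independent. In Section 3 we study the Galois action on intersection numbers, and in Section 4 we deduce the vanishing theorem. Section 5 contains the theorem of Castelnuovo--de Franchis type. We prove part (i) of Theorem \ref{main} in Section 6, and parts (ii) and (iii) in Section 7.

\section{Subvarieties of Hilbert modular varieties}

Since $d\leq e$, we may assume $e\geq d\geq 4$. Let $\Gamma\subset\SL_2(\cO_F)$ be a torsion-free congruence subgroup and let $X=\Gamma\backslash\HH^I$. Let $\cA\ra X$ be the abelian scheme with fibres $\CC^I/(\cO_F+\cO_F\tau)$. We write
$$
\tau_i=x_i+\ii\, y_i,\qquad z_i=a_i+b_i\tau_i\qquad (i\in I)
$$
for the coordinates on $\HH^I\times\CC^I$, with $x_i,y_i,a_i,b_i$ real. For forms $\alpha_i$ and an ordered subset $J\subset I$ we put $\alpha_J=\bigwedge_{i\in J}\alpha_i$. Pullbacks of forms are usually denoted by the same letter.

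Let $\cP\ra Z$ be a family of Prym varieties as in Theorem \ref{main}. After a generically finite base change and shrinking, $Z$ is smooth and $F$ acts on $\cP$ up to isogeny. The Rosati involution is trivial on $F$, so the monodromy lies in $\SL_2(F)$. After a further \'etale covering it lies in $\Gamma$. We obtain a morphism
$$
\varphi: Z\ra X
$$
and an $F$-linear isogeny $\cP\ra\varphi^*\cA$. Cutting $Z$ by very general hyperplanes and shrinking it again, we may assume that $\dim Z=d$ and that $d\varphi$ is injective everywhere. We are still free to replace $Z$ by an irreducible variety which is \'etale over it. Locally on $Z$ we lift $\varphi$ to $\HH^I$ and regard the $\tau_i$ as functions.

\begin{lem}\label{indep}
On a dense open subset of $Z$, any $d$ of the forms $d\tau_i$ are linearly independent.
\end{lem}

\begin{proof}
We use the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite[Theorem 1.1]{mpt}. Let $W\subset\HH^I\times X$ be an algebraic subvariety, and let $U$ be an irreducible component of its intersection with the graph of $\HH^I\ra X$. The theorem says that if $\dim U>\dim W-e$, then the image of $U$ in $X$ lies in a proper weakly special subvariety.

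Suppose that $d\tau_J$ vanishes identically on $Z$ for some $J$ with $|J|=d$. Choose $t\in Z$ with $\End_\QQ(\cP_t)=F$, and put
$$
W=\{\tau:\ \tau_j=\tau_j(t)\ \mbox{for all}\ j\in J\}\times\ov{\varphi(Z)}.
$$
Then $\dim W=e$, and there is a component $U$ of positive dimension through the point given by $t$. So $\varphi(t)$ lies in a proper weakly special subvariety of positive dimension. But the Hodge group of $\cP_t$ is $\Res_{F/\QQ}\SL_2$ by \cite{r}, so $\varphi(t)$ is Hodge generic in $X$. The weakly special subvarieties through such a point come from normal $\QQ$-subgroups, and $\Res_{F/\QQ}\SL_2$ is almost $\QQ$-simple. This is a contradiction.
\end{proof}

All local arguments below take place in this open subset. For $J\subset I$ we denote by $\langle J\rangle$ the span of the $d\tau_j$, $j\in J$, in the cotangent space of $Z$. By Lemma \ref{indep},
\begin{equation}\label{meet}
\langle J\rangle\cap\langle J'\rangle=\langle J\cap J'\rangle\qquad\mbox{whenever}\quad |J\cup J'|\leq d.
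\end{equation}

\begin{rem}
If $F$ has no subfields other than $\QQ$ and $F$, it suffices to assume in Theorem \ref{main} that $F\subset\End_\QQ(P)$. Indeed, if $d>0$, the derived Lie algebra of the generic Hodge group surjects onto each factor of $\mathfrak{sl}_2^I$. It is therefore a product of twisted diagonals, indexed by a $G$-stable partition of $I$. As $G$ is primitive, either $d\leq1$ or $\End_\QQ(P)=F$.
\end{rem}

\section{Galois conjugation of intersection numbers}

In this section and the next, $\rho:\tcC\ra Z$ is any smooth projective family of connected curves, and $\alpha:\tcC\ra\cA$ is a morphism over $\varphi$ which is nonconstant on the fibres. No covering is involved yet.

On $\HH^I\times\CC^I$ consider the $(1,0)$-forms
$$
\omega_i:=da_i+\tau_i\,db_i=dz_i-b_i\,d\tau_i .
$$
They are invariant under the lattice, and $\Gamma$ multiplies them by the inverse of the usual factor of automorphy. They satisfy
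\begin{equation}\label{domega}
d\omega_i=d\tau_i\wedge db_i,\qquad db_i=\frac{\omega_i-\ov\omega_i}{2\ii\,y_i}.
\end{equation}
On $\cA^2:=\cA\times_X\cA$ we mark the forms coming from the second factor with a prime. The following $(1,1)$-forms are globally defined on $\cA^2$:
$$
\lambda_i=\frac{dx_i\wedge dy_i}{4\pi y_i^2},\qquad
p_i^+=\frac{\ii}{2y_i}\,\omega_i\wedge\ov\omega{}'_i,\qquad
p_i^-=\frac{\ii}{2y_i}\,\omega'_i\wedge\ov\omega_i .
$$
The form
$$
p_i:=p_i^++p_i^-=da_i\wedge db'_i-db_i\wedge da'_i
$$
is closed. The forms
$$
\Lambda=\sum_i\lambda_i,\qquad
\Theta=\sum_i\frac{\ii}{2y_i}(\omega_i\wedge\ov\omega_i+\omega'_i\wedge\ov\omega{}'_i)
=\sum_i(da_i\wedge db_i+da'_i\wedge db'_i)
$$
are closed and semipositive.

For subsets $S,R\subset I$ with $|S|+|R|=d+2$ and $|R|\geq2$ we define
$$
N(S,R):=\int_{\tcC\times_Z\tcC}p_S\wedge\lambda_R .
$$
The map $\tcC\times_Z\tcC\ra\cA^2$ is generically finite. So this integral is a positive integer multiple of the integral over the Zariski closure $W$ of the image. We use Stokes' theorem on $W$ for forms with compact support.

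To deal with the cusps we cut off the $\lambda_i$. Move a cusp to infinity by an element of $\SL_2(F)$. Near it, the function $h=\sum\log y_i$ and the forms $\eta_i=dx_i/4\pi y_i$ are well defined on $X$, and $d\eta_i=\lambda_i$. Let $\chi:\RR\ra[0,1]$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $m\gg0$ put
$$
\lambda_{i,m}:=\lambda_i-\sum_{\rm cusps}d\big(\chi(h-m)\,\eta_i\big).
$$
These closed forms have compact support on $X$, and their classes in $H^2_c(X,\RR)$ do not depend on $m$. They are uniformly bounded in the Poincar\'e metric and tend pointwise to $\lambda_i$. We write $\lambda_{R,m}=\bigwedge_{i\in R}\lambda_{i,m}$.

\begin{lem}\label{conv}
Let $Q$ be a homogeneous polynomial of degree $s$ in the forms $p_i^\pm$, and let $|R|=r=d+2-s\geq1$. Then $\int_WQ\wedge\lambda_R$ converges absolutely. If any of the factors $\lambda_i$ are replaced by $\lambda_{i,m}$, the resulting integrals tend to it as $m\ra\infty$.
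\end{lem}

\begin{proof}
By the Cauchy--Schwarz inequality, all the integrands are bounded on $W$ by a fixed multiple of $\Lambda^r\wedge\Theta^s$. By dominated convergence it suffices to show that this form has finite integral. Near a cusp we have
$$
\Lambda_m:=\sum_i\lambda_{i,m}=(1-\chi(h-m))\,\Lambda+\chi'(h-m)\,\frac{\ii}{8\pi}\,\zeta\wedge\ov\zeta,
\qquad \zeta=\sum_i\frac{d\tau_i}{y_i}.
$$
So $\Lambda_m$ is semipositive. The integral $\int_W\Lambda_m^r\wedge\Theta^s$ is finite, and it is independent of $m$ by Stokes' theorem. Fatou's lemma gives the assertion.
\end{proof}

In the next proposition the Galois group moves $S$ and leaves $R$ unchanged.

\begin{prop}\label{galois}
The number $N(S,R)$ lies in the normal closure of $F$ in $\RR$, and
$$
\sigma\big(N(S,R)\big)=N(\sigma S,R)\qquad\mbox{for all}\ \sigma\in G.
$$
\end{prop}

\begin{proof}
The form $\lambda_i$ is the first Chern form of the automorphic line bundle of weight one at $i$. So its class in $H^2(X,\RR)$ is rational. This class is the image of $[\lambda_{i,m}]\in H^2_c(X,\RR)$, and hence it is also the image of some class in $H^2_c(X,\QQ)$. A product of two or more classes in $H_c^*(X)$ depends only on their images in $H^*(X)$. Therefore $[\lambda_{R,m}]\in H^*_c(X,\QQ)$. It follows that
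$$
\ell_R(\beta):=\int_{\tcC\times_Z\tcC}\beta\wedge\lambda_{R,m}
$$
defines a $\QQ$-valued linear form on $H^{2|S|}(\cA^2,\QQ)$, which is independent of $m$. By Lemma \ref{conv}, $N(S,R)=\ell_R(p_S)$.

For $u\in F$ put $p(u)=\sum_i i(u)\,p_i$. Its restriction to a fibre of $\cA^2$ has rational periods, since these are traces of elements of $F$. Moreover, multiplication by $2$ on $\cA^2$ multiplies $p(u)$ by $4$. By the Leray spectral sequence, the corresponding eigenspace of $H^2(\cA^2,\QQ)$ injects into the cohomology of a fibre. Hence the class of $p(u)$ is rational.

Let $(u_\nu)$ and $(u_\nu^\vee)$ be bases of $F$ which are dual for the trace form. Then $p_i=\sum_\nu i(u_\nu^\vee)\,p(u_\nu)$. So the class of $p_i$ has coefficients in the normal closure of $F$, and $\sigma$ takes it to the class of $p_{\sigma i}$. Applying $\ell_R$ gives the assertion.
\end{proof}

\section{The vanishing of adjoint forms}

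Integration over the fibres, denoted by $\rho_*$, commutes with $d$ and lowers the type by $(1,1)$. Let $T\subset I$ be an ordered subset with $k$ elements and let $l\notin T$. Locally on $Z$ we define the $(k-1,0)$-form
$$
A(T,l):=\rho_*(\omega_T\wedge\ov\omega_l).
$$
The aim of this section is to prove the following theorem.

\begin{thm}\label{vanish}
{\em (i)} If $|T|=2$ and $d\geq4$, then $A(T,l)=0$ for all $l\notin T$.

{\em (ii)} Let $|T|=3$. Suppose that $d\geq12$, or that $d=e\geq9$, or that $d\geq6$ and $T$ is as in $(*)$. Then $A(T,l)\wedge d\tau_T=0$ for all $l\notin T$.
\end{thm}

We start with the trivial vanishing mentioned in the introduction.

\begin{lem}\label{koszul}
For $S=T\cup\{l\}$ we have $A(T,l)\wedge d\tau_S=0$.
\end{lem}

\begin{proof}
The form $\rho_*\omega_S$ is zero because of its type. Differentiating and using \eqref{domega}, we get
$$
\sum_{j\in S}\pm\,\frac{d\tau_j}{y_j}\wedge A(S\setminus\{j\},j)=0 .
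$$
Now multiply by $d\tau_T$.
\end{proof}

\begin{lem}\label{pos}
{\em (i)} Let $|S|=3$ and $|R|=d-1$. Then $N(S,R)=0$ if and only if $A(S\setminus\{l\},l)\wedge d\tau_R=0$ for all $l\in S$.

{\em (ii)} Let $S=T\cup\{l\}$ with $|T|=3$, and let $R\supset T$ with $|R|=d-2\geq4$. Then $N(S,R)=0$ if and only if $A(T,l)\wedge d\tau_R=0$.
\end{lem}

\begin{proof}
We integrate first over the fibres of $\tcC\times_Z\tcC\ra Z$. For $S=T\cup\{l\}$, the form $p_S^+$ gives zero, since $\rho_*\omega_S=0$. The form $p_T^+\wedge p_l^-$ gives
\begin{equation}\label{square}
\frac{c}{\prod_{i\in S}y_i}\;A(T,l)\wedge\ov{A(T,l)},
\end{equation}
where $c\neq0$ depends only on $|T|$. Up to another such constant, the product of \eqref{square} with $\lambda_R$ is a nonnegative volume form. It vanishes exactly where $A(T,l)\wedge d\tau_R$ does.

(i): Expand $p_S$ into $8$ monomials in the $p_i^\pm$. Exchanging the two factors of $\tcC\times_Z\tcC$ exchanges $p_i^+$ and $p_i^-$. So the fibre integral of $p_S$ is twice the sum of the three forms \eqref{square}, $l\in S$. This gives (i).

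(ii): A direct computation with \eqref{domega} gives
$$
d\big(y_i^{-2}\,\omega_i\wedge\omega'_i\wedge d\ov\tau_i\big)=-8\pi\ii\;(p_i^+-p_i^-)\wedge\lambda_i ,
$$
and the form in brackets on the left is globally defined on $\cA^2$. Thus $2p_i^+\wedge\lambda_i$ is closed and cohomologous to $p_i\wedge\lambda_i$. Hence $(p_T-8p_T^+)\wedge\lambda_T$ is exact. Multiply it by $p_l\wedge\lambda_{R\setminus T,m}$. This form is closed, and it has compact support because $R\neq T$. Stokes' theorem and Lemma \ref{conv} give
$$
N(S,R)=8\int_{\tcC\times_Z\tcC} p_T^+\wedge(p_l^++p_l^-)\wedge\lambda_R .
$$
The assertion now follows from \eqref{square}.
\end{proof}

Lemmas \ref{koszul} and \ref{pos} show that $N(S,R)=0$ if $|S|\in\{3,4\}$ and $R\supset S$. We apply this to $\sigma S$ and use Proposition \ref{galois}. The result is that, for $|S|\in\{3,4\}$,
\begin{equation}\label{key}
N(S,R)=0\qquad\mbox{whenever}\ R\supset\sigma S\ \mbox{for some}\ \sigma\in G.
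\end{equation}

\begin{proof}[Proof of Theorem \ref{vanish}]
(i): Write $S=T\cup\{l\}=\{1,2,3\}$ and
$$
A_1=\rho_*(\ov\omega_1\wedge\omega_2\wedge\omega_3),\quad
A_2=\rho_*(\omega_1\wedge\ov\omega_2\wedge\omega_3),\quad
A_3=\rho_*(\omega_1\wedge\omega_2\wedge\ov\omega_3).
$$
Let $\sigma\in G$. By \eqref{key} and Lemma \ref{pos}, each $A_j$ lies in $\langle R\rangle$ for every $R\supset\sigma S$ with $|R|=d-1$. Let $R$ vary inside a fixed set of $d$ indices. Then \eqref{meet} gives $A_j\in\langle\sigma S\rangle$.

For each $i\in S$ choose $\sigma$ with $i\notin\sigma S$. Since $d\geq4$, there is a local holomorphic vector field which is killed by $\langle\sigma S\rangle$ but not by $d\tau_i$. A general linear combination $v$ of these three fields satisfies
$$
A_j(v)=0\quad\mbox{and}\quad v_j:=d\tau_j(v)/y_j\neq0\qquad(j=1,2,3).
$$
By \eqref{domega}, the $(1,1)$-part of $dA_3$ is given by
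$$
-2\ii\;\ov\partial A_3=\frac{d\tau_1}{y_1}\wedge\ov A_2+\frac{d\tau_2}{y_2}\wedge\ov A_1+\frac{d\ov\tau_3}{y_3}\wedge A_3 .
$$
Contract this with $v$. The left hand side gives zero, because $v$ is holomorphic and $A_3(v)=0$. Hence $v_1\ov A_2+v_2\ov A_1=0$. The same holds after a cyclic permutation of the indices. So any two of the three forms $\ov A_j/v_j$ have sum zero, and therefore all of them vanish.

(ii): Put $S=T\cup\{l\}$ and work at a fixed point of $Z$. By Lemma \ref{koszul} there is a covector $\beta$ with
$$
A(T,l)\wedge d\tau_T=\beta\wedge d\tau_S .
$$
We have to show that $\beta\in\langle S\rangle$. We claim that
\begin{equation}\label{beta}
\beta\in\langle S\cup\sigma S\rangle\qquad\mbox{if}\ \ l\notin\sigma S\ \mbox{and}\ |S\cup\sigma S|<d .
\end{equation}
To see this, choose a set $B\supset S\cup\sigma S$ of $d$ indices. For $j\in B\setminus(S\cup\sigma S)$, the set $R=B\setminus\{j,l\}$ contains $T$ and $\sigma S$. By \eqref{key} and Lemma \ref{pos} we have $A(T,l)\wedge d\tau_R=0$, which means that $\beta\in\langle B\setminus\{j\}\rangle$. Intersecting over $j$ gives \eqref{beta}.

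Suppose first that $d\geq 6$ and that $T$ is as in $(*)$. The orbit of $l$ under the stabilizer of $T$ contains two further elements $l'$ and $l''$. By \eqref{beta} and \eqref{meet},
$$
\beta\in\langle S\cup\{l'\}\rangle\cap\langle S\cup\{l''\}\rangle=\langle S\rangle .
$$

In the other two cases $e\geq d\geq9$. Since $G$ is transitive, a given index lies in $\sigma S$ for a proportion $4/e<1/2$ of the elements $\sigma\in G$. So any two indices are avoided by some $\sigma S$. By \eqref{beta} there is a set $J$ with $|J|\leq4$ and $\beta\in\langle S\cup J\rangle$. Take such a $J$ minimal, and suppose that it contains an element $j$. Then $j\notin S$. Choose $\sigma$ with $j,l\notin\sigma S$. The set $S\cup J\cup\sigma S$ has at most $\min(12,e)\leq d$ elements. Hence \eqref{beta} and \eqref{meet} give $\beta\in\langle S\cup(J\cap\sigma S)\rangle$, which contradicts the minimality of $J$. So $J$ is empty.
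\end{proof}

\section{A theorem of Castelnuovo--de Franchis type}

Let $\cD\ra\Delta$ be a smooth proper holomorphic family of connected curves $D_t$. A holomorphic $k$-form on $\cD$ has a {\it vertical part}, whose value at $t$ lies in $\bigwedge^{k-1}T_t^*\Delta\otimes H^0(D_t,K_{D_t})$. The vertical part is zero if and only if the form is pulled back from $\Delta$.

The restrictions of a closed $1$-form to the fibres have locally constant periods. So closed holomorphic $1$-forms which are linearly independent on one fibre are so on all fibres, if $\Delta$ is connected.

\begin{prop}\label{cdf}
Let $\Delta\subset Z$ be an embedded polydisc of dimension $r\in\{1,2\}$, and let $\cD\ra\Delta$ be as above. Let $\xi_0,\dots,\xi_r$ be closed holomorphic $1$-forms on $\cD$ which are linearly independent on the fibres. Suppose that for each $t$ their classes lie in $H_t\otimes\CC$, where $H_t\subset H^1(D_t,\QQ)$ is a Hodge substructure isomorphic to a quotient of a sum of copies of $H^1(\cP_t,\QQ)$. Then $\xi_0\wedge\dots\wedge\xi_r$ is not identically zero.
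\end{prop}

\begin{proof}
Suppose that the product is zero. We shall find a smooth projective variety $V$, a meromorphic map $\gamma:\cD\dashrightarrow V$ which is generically a submersion, and a closed rational $1$-form $\eta$ on $V$ with $\gamma^*\eta=\xi_0$.

This gives a contradiction, as follows. Let $U\subset V$ be the complement of the poles of $\eta$. For $t$ in a nonempty open subset of $\Delta$, the map $\gamma$ induces a morphism $\gamma_t:D_t\ra V$ whose image meets $U$. The map $H^1(U)\ra H^1(\gamma_t^{-1}U)$ is strict for the weight filtrations \cite{de}. Hence the class of $\xi_0$ on $D_t$ lies in $\gamma_t^*H^1(V,\CC)$. So $H_t\cap\gamma_t^*H^1(V,\QQ)\neq0$, and $\cP_t$ has a simple factor in common with $\Alb V$. Now $\cP_t$ is isogenous to a power of a simple abelian variety, because the rational homology of each isotypic factor has even dimension over $F$. So these $\cP_t$ fall into finitely many isogeny classes, and give only countably many points of $X$. This is impossible, since $d\varphi$ is injective.

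\smallskip
{\it The case $r=1$.} (This is the classical argument.) Write $\xi_1=u\,\xi_0$. Since both forms are closed, $du=u'\xi_0$ for a meromorphic function $u'\neq0$. Near a general point of a fibre, $u$ and $u'$ are functions of a primitive of $\xi_0$, and this primitive is a local coordinate on the fibre. So an algebraic relation between $u$ and $u'$ on one fibre holds on all of $\cD$. We take for $V$ the curve with function field $\CC(u,u')$, and $\eta=du/u'$.

\smallskip
{\it The case $r=2$.} By the first case, $\xi_0\wedge\xi_1$ does not vanish identically over any curve in $\Delta$. Let $K$ be the field of meromorphic functions $h$ on $\cD$ with $dh\wedge\xi_0\wedge\xi_1=0$. Near a general point, these are functions of local primitives $w_0,w_1$ of $\xi_0,\xi_1$. The formula
$$
dh=(\partial_0h)\,\xi_0+(\partial_1h)\,\xi_1
$$
defines commuting derivations of $K$. We have $\xi_2=u_0\xi_0+u_1\xi_1$, and $d\xi_2=0$ implies that $u_0,u_1\in K$ and $\partial_1u_0=\partial_0u_1$. The functions $u_0,u_1$ are not both constant.

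We claim that any three elements $h_1,h_2,h_3\in K$ are algebraically dependent. The proof is Siegel's counting argument, as used in \cite{ha} for subvarieties with ample normal bundle. The vertical part of $\xi_0\wedge\xi_1$ is a linear map $T_t\Delta\ra H^0(K_{D_t})$. It is injective for general $t$. Otherwise $\xi_0\wedge\xi_1$ would vanish over the integral curves of a line field in its kernel. For such $t$, the vertical part therefore spans generically a line subbundle
$$
L\subset T_t^*\Delta\otimes\cO_{D_t}\qquad\mbox{with}\quad\deg L<0 .
$$
At a general point of $D_t$, the fibre of $L$ consists of the combinations of $\xi_0$ and $\xi_1$ which are conormal to $D_t$.

Let $E$ be the sum of the polar divisors of the $h_i$, and fix a general $t$ with $D_t\not\subset E$. A polynomial $h\neq0$ of degree $\leq m$ in the $h_i$ is a section of $\cO_\cD(mE)$. If it vanishes to order $k$ along $D_t$, its leading term is a section of $S^kT^*_t\Delta\otimes\cO_{D_t}(mE)$. Near a general point of $D_t$, the map $(w_0,w_1)$ is a submersion which embeds $D_t$ as a smooth curve $\{q=0\}\subset\CC^2$. There $h$ is the product of $q^k$ and a function which is not zero on $D_t$, and $dq$ generates $L$. So the leading term is a section of $L^k(mE)$. The functions $h$ thus span a space of dimension at most
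$$
\sum_{k\geq0}h^0\big(D_t,L^k(mE)\big)=O(m^2).
$$
There are $\binom{m+3}{3}$ monomials of degree $\leq m$, which proves the claim.

Next we show that there are $h,h'\in K$ with $dh\wedge dh'\neq0$. Suppose not, and let $h\in K$ be nonconstant. Locally $\partial_ih=g_i(h)$ for functions $g_i$ of one variable, and $\partial_0\partial_1h=\partial_1\partial_0h$ gives $g_0'g_1=g_1'g_0$. So $[\partial_0h:\partial_1h]$ is constant. After a constant linear change of $\xi_0,\xi_1$ we have $\partial_1h=0$, and then $\partial_1=0$ on $K$. Thus $\partial_0u_1=\partial_1u_0=0$, and $u_1$ is constant. Then $(\xi_2-u_1\xi_1)\wedge\xi_0=0$, contrary to the case $r=1$.

By the claim, the field generated by $h,h'$ and their four first derivatives is the function field of a surface $V$. The form $\xi_0$ is a linear combination of $dh$ and $dh'$ with coefficients in this field. So it is the pullback of a rational form $\eta$ on $V$, and $\eta$ is closed because $\xi_0$ is.
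\end{proof}

\section{Coverings of degree at least three}

We return to a family of coverings $f:\tcC\ra\cC$ of degree $n\geq2$ over $Z$. Let $\psi:J\tcC\ra\varphi^*\cA$ be the composition of $n-f^*\Nm_f:J\tcC\ra\cP$ with the isogeny of Section 2. We apply the preceding sections to the Abel--Prym map
$$
\alpha:\tcC\ra\cA,\qquad \alpha(x)=\psi\big(nx-f^*f(x)\big).
$$
On each fibre there is an orthogonal decomposition
$$
H^0(K_{\tC})=f^*H^0(K_C)\oplus H^0(K_{\tC})^-,\qquad H^0(K_{\tC})^-=\Ker\Tr_f .
$$
The $\omega_i$ restrict to a basis of eigenforms of $H^0(K_{\tC})^-$. This basis is orthogonal, because the Rosati involution is trivial on $F$.

Let $\Delta\subset Z$ be an embedded polydisc on which the $\tau_i$, $i\in T$, are constant. Over $\Delta$ the forms $\omega_i=dz_i$, $i\in T$, are closed and holomorphic. They have trace zero, since the sum of $\alpha$ over a fibre of $f$ is zero. The restriction of $A(T,l)$ to $\Delta$ is obtained by pairing the vertical part of $\omega_T$ with $\ov\omega_l$. So the conclusion of Theorem \ref{vanish} implies that
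\begin{equation}\label{vertical}
\mbox{the vertical part of $\omega_T$ has values in}\quad f^*H^0(K_C)\oplus\bigoplus_{i\in T}\CC\,\omega_i .
\end{equation}

After an \'etale base change, the normalized irreducible components of the curves $\tC\times_C\tC$ form smooth families over $Z$. Let $\cD\ra Z$ be one of them, with projections $q,q':\cD\ra\tcC$.

\begin{prop}\label{sign}
If $d\geq4$, then for general $t\in Z$ there is a sign $\epsilon=\pm1$ such that $q'^*\omega=\epsilon\,q^*\omega$ on $D_t$ for all $\omega\in H^0(K_{\tC_t})^-$.
\end{prop}

\begin{proof}
Let $j\neq k$. Since $d\geq4$, there is a $2$-dimensional polydisc $\Delta$ through $t$ on which $\tau_j$ and $\tau_k$ are constant. We work over $\Delta$ and put $\Phi=\frac1n\Tr_f(\omega_j\wedge\omega_k)$. By Theorem \ref{vanish} (i) and \eqref{vertical}, there are holomorphic $1$-forms $\beta_j,\beta_k$ on $\Delta$ such that
$$
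\omega_j\wedge\omega_k-f^*\Phi-\omega_j\wedge\beta_k-\beta_j\wedge\omega_k
$$
has vertical part zero. This form is pulled back from $\Delta$ and has trace zero, so it vanishes. Differentiating and taking vertical parts shows that $\beta_j$ and $\beta_k$ are closed. The closed forms $\xi_j=\omega_j-\beta_j$ and $\xi_k=\omega_k-\beta_k$ satisfy $\xi_j\wedge\xi_k=f^*\Phi+\beta_j\wedge\beta_k$. Since $fq=fq'$, we get
\begin{equation}\label{sheets}
q'^*\xi_j\wedge q'^*\xi_k=q^*\xi_j\wedge q^*\xi_k .
\end{equation}
In particular
\begin{equation}\label{triple}
q'^*\xi_j\wedge q^*\xi_j\wedge q^*\xi_k=0 .
\end{equation}
By Proposition \ref{cdf} with $r=2$, these three forms are linearly dependent on $D_t$. So $q'^*\omega_j$ lies in the span of $q^*\omega_j$ and $q^*\omega_k$ on $D_t$. This holds for every $k\neq j$. Hence, for every $j$,
$$
q'^*\omega_j=\epsilon_j\,q^*\omega_j\quad\mbox{on}\ D_t,\qquad\mbox{with}\ \epsilon_j\in\CC .
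$$

Return to the polydisc $\Delta$ attached to $j$ and $k$. The closed form $c=q'^*\xi_j-\epsilon_j\,q^*\xi_j$ vanishes on one fibre, so it is pulled back from $\Delta$. By \eqref{triple}, $c\wedge q^*\xi_j\wedge q^*\xi_k=0$. If $c\neq0$, then $q^*\xi_j\wedge q^*\xi_k$ is divisible by $c$ wherever $c$ is nonzero. It therefore vanishes over the integral curves of $c=0$, contrary to Proposition \ref{cdf} with $r=1$. So $q'^*\xi_j=\epsilon_j\,q^*\xi_j$, and likewise for $k$.

The right hand side of \eqref{sheets} is nonzero, again by Proposition \ref{cdf}. We conclude that $\epsilon_j\epsilon_k=1$ for all $j\neq k$. As $e\geq3$, all the $\epsilon_j$ are equal to the same sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} {\em (i)}]
Suppose that $n\geq3$ and $d\geq4$, and fix a general $t$. Over a small general disc in $C$ the covering has $n$ sheets. By Proposition \ref{sign}, a form $\omega\in H^0(K_{\tC})^-$ agrees on any sheet with its restriction to the first one, up to a sign which is independent of $\omega$. Since $\Tr_f\omega=0$, exactly half of the signs are positive. As $n\geq3$, a sheet other than the first has positive sign.

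So there is a component $D$ of $\tC\times_C\tC$, different from the diagonal, with $q'^*=q^*$ on $H^0(K_{\tC})^-$. The same equality holds on $f^*H^0(K_C)$, and hence on all of $H^0(K_{\tC})$. Thus $q$ and $q'$ have the same composition with the canonical map of $\tC$, a curve of genus $\geq e\geq4$. Since $q\neq q'$, they differ by a hyperelliptic involution. But this involution acts by $-1$ on $H^0(K_{\tC})$, a contradiction.
\end{proof}

\section{Double coverings}

Let $n=2$ and let $\iota$ be the involution of the covering. Then $\alpha\circ\iota=-\alpha$, so $\iota^*\omega_i=-\omega_i$. A product of two of these forms is pulled back from $\cC$, and the argument of Section 6 gives no information. We therefore use three forms.

\begin{prop}\label{three}
Let $T=\{1,2,3\}\subset I$, and let $\Delta\subset Z$ be a $4$-dimensional embedded polydisc on which $\tau_1,\tau_2,\tau_3$ are constant. There are no holomorphic $2$-forms $\beta_i$ on $\Delta$ such that, over $\Delta$,
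\begin{equation}\label{cubic}
\omega_1\wedge\omega_2\wedge\omega_3=\omega_1\wedge\beta_1+\omega_2\wedge\beta_2+\omega_3\wedge\beta_3 .
\end{equation}
\end{prop}

\begin{proof}
Suppose that \eqref{cubic} holds. It suffices to find a germ of a surface in $\Delta$ on which all the $\beta_i$ restrict to zero. Over this surface $\omega_T$ vanishes, which contradicts Proposition \ref{cdf}.

Differentiating \eqref{cubic} and taking vertical parts shows that the $\beta_i$ are closed. Multiplying \eqref{cubic} by two of the $\omega_i$ gives $\omega_T\wedge\beta_j=0$ for each $j$. Multiplying it by $\beta_j$ then gives $\sum_i\omega_i\wedge\beta_i\wedge\beta_j=0$. Taking vertical parts again, we obtain
$$
\beta_i\wedge\beta_j=0\qquad\mbox{for all}\ i,j .
$$
So at each point the $\beta_i$ span a linear space of decomposable elements of $\bigwedge^2\CC^4$. Recall that the Klein quadric contains two families of planes, and that each line on it lies in a plane of either family. After shrinking $\Delta$, we are therefore in one of two cases.

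1) There is a nowhere vanishing holomorphic vector field $v$ which lies in the kernel of all the $\beta_i$. Then any surface swept out by integral curves of $v$ has the required property.

2) There is a holomorphic coframe $c_0,\dots,c_3$ with $\beta_i=c_0\wedge c_i$. From $d\beta_i=0$ we get $c_0\wedge dc_0\wedge c_i=0$ for all $i$, and hence $c_0\wedge dc_0=0$. By the theorem of Frobenius, the equation $c_0=0$ has integral hypersurfaces. Any surface in one of them has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} {\em (ii)} and {\em (iii)}]
Suppose that $d\geq12$, or that $d=e\geq9$, or that $d\geq7$ and $F$ satisfies $(*)$. In each case there is a triple $T$ to which Theorem \ref{vanish} (ii) applies. Since $d-3\geq4$, there is a $4$-dimensional polydisc $\Delta\subset Z$ on which the $\tau_i$, $i\in T$, are constant.

Over $\Delta$ the form $\omega_T$ is anti-invariant under $\iota$. So its vertical part has no component in $f^*H^0(K_C)$. By \eqref{vertical} there are holomorphic $2$-forms $\beta_i$ on $\Delta$ such that $\omega_T-\sum_{i\in T}\omega_i\wedge\beta_i$ is pulled back from $\Delta$. This difference is both invariant and anti-invariant, so it is zero. That contradicts Proposition \ref{three} and completes the proof of Theorem \ref{main}.
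\end{proof}

\begin{rem}
For $|S|=4$ the vanishing \eqref{key} has content as soon as $d\geq6$, just above the dimension of the quintic families. Under $(*)$, the bound $5$ would follow from Proposition \ref{three} for a polydisc of dimension $3$. We have not been able to prove the proposition in that case.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ag} D. Agostini, {\it On the Prym map for cyclic covers of genus two curves}. arXiv:2001.06264.

\bibitem{bm} M. Bainbridge, M. M\"oller, {\it The locus of real multiplication and the Schottky locus}. J. reine angew. Math. 686 (2014).

\bibitem{ch} J. Chen, {\it On the Coleman--Oort conjecture}. arXiv:2612.29287.

\bibitem{cgt} C. Ciliberto, G. van der Geer, M. Teixidor i Bigas, {\it On the number of parameters of curves whose Jacobians possess nontrivial endomorphisms}. J. Algebraic Geom. 1 (1992).

\bibitem{cp} A. Collino, G. P. Pirola, {\it The Griffiths infinitesimal invariant for a curve in its Jacobian}. Duke Math. J. 78 (1995).

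\bibitem{cf} E. Colombo, P. Frediani, {\it On the dimension of totally geodesic submanifolds in the Prym loci}. arXiv:2101.05189.

\bibitem{cfgp} E. Colombo, P. Frediani, A. Ghigi, M. Penegini, {\it Shimura curves in the Prym locus}. arXiv:1706.02364.

\bibitem{dz} A. J. de Jong, S.-W. Zhang, {\it Generic abelian varieties with real multiplication are not Jacobians}. In: Diophantine geometry, CRM Series 4, Ed. Norm., Pisa (2007).

\bibitem{de} P. Deligne, {\it Th\'eorie de Hodge II}. Publ. Math. IH\'ES 40 (1971).

\bibitem{ds} R. Donagi, R. Smith, {\it The structure of the Prym map}. Acta Math. 146 (1981).

\bibitem{e} J. Ellenberg, {\it Endomorphism algebras of Jacobians}. Adv. Math. 162 (2001).

\bibitem{fa} N. Fakhruddin, {\it Algebraic cycles on generic abelian varieties}. Compositio Math. 100 (1996).

\bibitem{gm} G. P. Grosselli, A. Mohajer, {\it Shimura subvarieties in the Prym locus of ramified Galois coverings}. arXiv:2106.05704.

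\bibitem{ha} R. Hartshorne, {\it Cohomological dimension of algebraic varieties}. Ann. of Math. 88 (1968).

\bibitem{lo} H. Lange, A. Ortega, {\it The Prym map of degree-7 cyclic coverings}. arXiv:1501.07511.

\bibitem{mpt} N. Mok, J. Pila, J. Tsimerman, {\it Ax--Schanuel for Shimura varieties}. Ann. of Math. 189 (2019).

\bibitem{nops} J. C. Naranjo, A. Ortega, G. P. Pirola, I. Spelta, {\it Simplicity of some Jacobians with many automorphisms}. Preprint (2024).

\bibitem{n} M. Nori, {\it Algebraic cycles and Hodge theoretic connectivity}. Invent. Math. 111 (1993).

\bibitem{o} A. Ortega, {\it Vari\'et\'es de Prym associ\'ees aux rev\^etements $n$-cycliques d'une courbe hyperelliptique}. Math. Z. 245 (2003).

\bibitem{pz} G. P. Pirola, F. Zucconi, {\it Variations of the Albanese morphisms}. J. Algebraic Geom. 12 (2003).

\bibitem{r} K. Ribet, {\it Hodge classes on certain types of abelian varieties}. Amer. J. Math. 105 (1983).

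\end{thebibliography}

\end{document}
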